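\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\del}{\partial}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\title[A mountain pass theorem without convexity]{A mountain pass theorem for minimal hypersurfaces with non-extremal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 2$ we show that a closed submanifold of $\R^{n+1}$ which bounds two strictly stable, oriented, embedded minimal hypersurfaces bounds a third minimal hypersurface, with no convexity assumption. The main step is to prove that a stable minimal hypersurface with linear boundary and Euclidean area growth is flat if it lies in a wedge of angle less than $2\pi$.
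\end{abstract}

\maketitle

\section{Introduction}

The mountain pass theorem of Morse--Tompkins \cite{MT} and Shiffman \cite{Sh} produces an unstable minimal disc from two strict local minima with the same contour. Its method is parametric, as is that of the later work \cite{JS}. It is therefore confined to surfaces, and does not prevent them from crossing themselves. White asked whether two strictly stable embedded minimal hypersurfaces in $\R^{n+1}$ with the same boundary $\gamma$ force a third smooth minimal hypersurface with that boundary (Question (Q) in \cite{DLR}). De Lellis and Ramic \cite{DLR} proved this for oriented hypersurfaces, up to the usual singular set, when $\gamma$ lies on the boundary of a strictly convex set and the two hypersurfaces meet only along $\gamma$. Montezuma \cite{Mon} removed the second hypothesis.

In this paper we remove the first.

\begin{theorem}\label{thm:main1}
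Let $n\ge2$, and let $\Sigma_0,\Sigma_1\subset\R^{n+1}$ be smooth, compact, oriented, embedded, strictly stable minimal hypersurfaces with the same oriented boundary $\gamma$ and no common component. Then $\gamma$ bounds a third minimal hypersurface. Precisely, there is a compactly supported integral varifold $V\ne|\Sigma_0|,|\Sigma_1|$, stationary in $\R^{n+1}\setminus\gamma$, such that:
\begin{enumerate}
\item $\spt V\setminus\gamma$ is smooth and embedded away from a compact set of dimension at most $n-7$ which is disjoint from $\gamma$;
\item near each $p\in\gamma$ we have $V=|S|+q|S'|$ for an integer $q\geq0$, where $S$ is a smooth embedded minimal hypersurface with boundary $\gamma$, and $S'$ is a smooth embedded minimal hypersurface without boundary which is tangent to $\gamma$ at $p$.
\end{enumerate}
If $\gamma$ is connected, then $V$ has multiplicity one. If $\gamma$ lies on the boundary of a strictly convex set, then $V$ has multiplicity one and $q=0$ at every $p$.
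\end{theorem}

Common components can be deleted beforehand, and they do not occur when $\gamma$ is connected and $\Sigma_0\neq\Sigma_1$. For connected $\gamma$ and $n\le 6$, the third hypersurface is a smooth minimal immersion of a compact manifold with boundary. It is an embedding, except that its interior may touch $\gamma$ tangentially. We are not able to exclude such contact, which has a counterpart in the free boundary min-max theory of \cite{LZ}. It disappears if one removes a thin collar of the boundary, which moves $\gamma$ by an arbitrarily small amount.

Convexity is used in \cite{DLR,Mon} to confine the min-max hypersurface, near $\gamma$, to a wedge of angle less than $\pi$. There an argument of White gives boundary curvature estimates. Without convexity, the barriers at hand are $\Sigma_0$ and $\Sigma_1$ themselves, and they can enclose any angle less than $2\pi$. Theorem \ref{thm:main1} rests on a curvature estimate in this whole range (Theorem \ref{thm:curv}), which we prove together with the following Bernstein-type theorem. It has no restriction on the dimension.

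\begin{theorem}\label{thm:main2}
Let $n\geq2$, and let $L\subset\R^{n+1}$ be an $(n-1)$-dimensional subspace. Let $\Sigma$ be a connected, properly embedded, two-sided, stable minimal hypersurface with boundary $L$, smooth apart from a closed set of dimension at most $n-7$ disjoint from $L$. Suppose that $\sup_{R>0} R^{-n}\mathcal H^n(\Sigma\cap B_R)<\infty$, and that $\Sigma$ lies in a wedge with edge $L$ and opening angle less than $2\pi$. Then $\Sigma$ is a half-hyperplane.
\end{theorem}

Edelen and Wang \cite{EW} proved that a mass-minimizing boundary in a half-space with linear boundary data is flat, in every dimension, and their paper is our starting point. Minimizing cones with linear boundary were classified by Hardt and Simon \cite{HS}. For smooth surfaces in $\R^3$, Theorem \ref{thm:main2} follows from P\'erez's classification \cite{Pe} of stable surfaces with quadratic area growth bounded by a line. Stable hypersurfaces with free or capillary boundary have recently been studied in \cite{BLPS,WZ}. To our knowledge Theorem \ref{thm:main2} is new for $n\ge3$, and Theorem \ref{thm:main1} for all $n\ge2$.

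\vspace{3mm}

The angle $2\pi$ is sharp, and the sheet $S'$ cannot be left out of the local theory.

\begin{example}
The half $\{u\ge v\}$ of Enneper's surface
\[
(u-u^3/3+uv^2,\ -v+v^3/3-u^2v,\ u^2-v^2)
\]
is area-minimizing \cite{Wh}, has quadratic area growth, and is bounded by the line $\{x_3=x_1+x_2=0\}$. It misses the half-plane $\{x_3=0,\ x_1+x_2<0\}$, so it lies in a wedge of angle exactly $2\pi$. Its product with $\R^{n-2}$ gives an example for each $n$.

The hypersurfaces $\{x_n\ge0,\ x_{n+1}=0\}\cup\{x_n=-1/k\}$ are stable and embedded, and lie in a fixed wedge of angle $3\pi/2$. In their limit a hyperplane touches the boundary of the half-hyperplane.
\end{example}

The idea we take from \cite{EW} is that the half-hyperplanes rotating about $L$ are barriers. This makes confined cones flat in every dimension, so that one can argue by blowing down. In \cite{EW} the cone at infinity is a single half-hyperplane, and monotonicity ends the proof. For a stable hypersurface the cone may have many pages, and we must show that they are not joined near $L$. We study the length $g$ of the component of the unit normal along $L$. If $g$ is a nonzero Jacobi field, then the conormal turns monotonically along $L$, and a balancing of forces makes it turn by at least $2\pi$. The wedge forbids this. By compactness and induction on the density, $g$ then fails to be a Jacobi field by a definite amount wherever it is large. Stability converts this failure into a Caccioppoli inequality, and a De Giorgi iteration gives $g=0$. The function $g$ is analogous to the test function of Sternberg and Zumbrun \cite{SZ}. Iterating on truncations of a tilt function is an idea of Bellettini \cite{Bel}.

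Section \ref{sec:prelim} reduces Theorem \ref{thm:main1} to a statement about limits of stable hypersurfaces. If $\Sigma_0$ and $\Sigma_1$ do not bound a region, the third hypersurface is found by minimization. If they do, we use a one-parameter min-max argument in that region, following the scheme of Almgren and Pitts \cite{Pi} and of \cite{CDL}. We give it in full, since \cite{DLR,Mon} assume convexity.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$. We refer to \cite{Sim} for currents and varifolds. We write $[\Sigma]$ for the current of an oriented submanifold and $\mass$ for mass. The varifolds induced by $\Sigma$ and by a current $T$ are $|\Sigma|$ and $|T|$. The weight, first variation and density of a varifold are $\|V\|$, $\delta V$ and $\Theta(V,p)$. The set $\reg V$ consists of the points near which $\spt V$ is a smooth embedded hypersurface, and $\sing V$ is the rest of the support. A set of negative dimension is empty. Balls $B_r(x)$ are open, and $B_r=B_r(0)$.

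On $\reg V$ let $A$ be the second fundamental form, and put
\[
Q(u,v)=\int(\nabla u\cdot\nabla v-|A|^2uv)\,d\|V\|.
\]
We call an integral $n$-varifold $V$ \emph{stable} in an open set $U$ if it is stationary in $U$, $\dim(\sing V\cap U)\le n-7$, and $Q(u,u)\ge0$ for all $u\in C^1_c(\reg V\cap U)$. The singular set then has zero capacity, and $|A|$ is locally square integrable. The usual cutoff argument extends the stability inequality, integration by parts, and the Michael--Simon inequality \cite{MS} to bounded, locally Lipschitz functions on $\reg V$ which have finite Dirichlet integral and vanish outside a compact subset of $U$.

We quote the following results. In them $\gamma$ is a smooth, properly embedded $(n-1)$-dimensional submanifold of $U$.

\begin{theorem}\label{thm:facts}\
\begin{enumerate}
\item \textup{(\cite{SS})} Stable varifolds in $U$ with locally bounded masses have a subsequence converging to a stable varifold $V$. Near each point of $\reg V$ their supports are finite unions of disjoint graphs, which converge smoothly.

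\item \textup{(\cite{Ilm})} If $V$ is stationary and integral, and $\dim\sing V\le n-7$, then the components of $\spt V$ form a locally finite family, and each has connected regular part. In particular each carries a constant multiplicity.

\item \textup{(\cite{All75})} Let $V$ be an integral varifold in $U$, stationary in $U\setminus\gamma$, with $\|V\|(\gamma)=0$, and let $p\in\gamma$. Then $e^{Cr}r^{-n}\|V\|(B_r(p))$ is nondecreasing for $r<r_1$, where $C$ and $r_1$ are locally uniform in $p$ and in $\gamma$. If $\gamma$ is affine, this holds with $C=0$ for all balls in $U$, and the ratio is constant only for a cone. If $\Theta(V,p)=1/2$, then near $p$ the varifold $V$ is a smooth embedded hypersurface with boundary $\gamma$.

\item \textup{(\cite{HS}, \cite[\S37]{Sim})} If an integral current $T$ with $\del T=[\gamma]$ is locally mass-minimizing, then $\dim(\sing|T|\setminus\gamma)\le n-7$. Near each point of $\gamma$ we have $T=[S]+q[S']$, with $S,S',q$ as in Theorem \ref{thm:main1}(b), and $S\subset S'$ if $q>0$.

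\item \textup{(\cite{IM})} A smooth, compact, oriented, embedded, strictly stable minimal hypersurface is the unique minimizer of mass among the integral currents with the same boundary in some neighborhood of it in the flat norm.

\item \textup{(\cite[Chapters 3 and 7]{Pi}, \cite[\S7]{SS})} Let $V$ be stationary in $U$. Suppose that each $p\in U$ has a radius $\rho(p)>0$ such that $V$ is almost minimizing in every annulus about $p$ of outer radius less than $\rho(p)$. Then $V$ is integral in $U$ and $\dim(\sing V\cap U)\le n-7$.
\end{enumerate}
\end{theorem}

In (f), $V$ is \emph{almost minimizing} in $O$ if there are $\eps_j\to0$, $\delta_j>0$, and integral currents $T_j$ without boundary in $O$, with $|T_j|\to V$ in $O$ and the following property. Take any finite sequence which starts at $T_j$, whose terms differ from $T_j$ by cycles supported in $O$ and have mass at most $\mass(T_j)+\delta_j$, and whose steps have flat norm at most $\delta_j$. Then its last term has mass at least $\mass(T_j)-\eps_j$. Item (f) is usually stated in a closed manifold, but its proof is local.

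\begin{definition}\label{def:adm}
A sequence $\Sigma_k$ is \emph{admissible} in $U$, with boundary $\gamma$ and limit $V$, if the following hold.
\begin{enumerate}
\item There are open sets $U_k$, which eventually contain each compact subset of $U$, and smooth properly embedded $\gamma_k\subset U_k$, which converge to $\gamma$ smoothly with multiplicity one.
\item $\Sigma_k=\spt|\Sigma_k|$ in $U_k$, and $|\Sigma_k|$ is stable in $U_k\setminus\gamma_k$. Near each point of $\gamma_k$, the set $\Sigma_k$ is a smooth embedded hypersurface with boundary $\gamma_k$.
\item $\Sigma_k\cap(\gamma_k+K)=\emptyset$ for a nonempty open cone $K$ independent of $k$.
\item $|\Sigma_k|\to V$ as varifolds in $U$.
\end{enumerate}
\end{definition}

By Theorem \ref{thm:facts}(a,c), the limit is stable in $U\setminus\gamma$ and $\|V\|(\gamma)=0$. Its support misses $\gamma+K$.

\vspace{3mm}

For the rest of this section $\Sigma_0,\Sigma_1,\gamma$ are as in Theorem \ref{thm:main1}. Let $f$ be an integer-valued $BV_{\rm loc}$ function which is constant near infinity, and let $[f]$ be the $(n+1)$-current with multiplicity $f$. We put
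\[
T_f=[\Sigma_0]+\del[f],\qquad m(f)=\mass(T_f).
\]
Every compactly supported integral current with boundary $[\gamma]$ is $T_f$ for a unique compactly supported $f$. Let $h$ be the one with $T_h=[\Sigma_1]$. Locally $h$ is a constant plus a difference of two indicator functions, so it is bounded. We write $\vee$ and $\wedge$ for maximum and minimum.

\begin{lemma}\label{lem:order}
There are $\eps_0,r_0>0$ such that the following hold.
\begin{enumerate}
\item Let $b=c$ or $b=h+c$, for an integer $c$. If $(b-f)^+$ has $L^1$ norm at most $\eps_0$, or vanishes outside a ball of radius $r_0$, then $m(f\vee b)\le m(f)$. If $(f-b)^+$ does, then $m(f\wedge b)\le m(f)$.
\item If neither $h$ nor $-h$ is an indicator function, there is a compactly supported, locally mass-minimizing $T$ with $\del T=[\gamma]$ and $|T|\ne|\Sigma_0|,|\Sigma_1|$.
\item If $h$ is an indicator function, then $h=1_\Omega$ for a bounded open set $\Omega$ with Lipschitz boundary $\Sigma_0\cup\Sigma_1$.
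\end{enumerate}
\end{lemma}

\begin{proof}
In a ball disjoint from $\gamma$ we can write $[\Sigma_0]=\del[u]$, and then $\|T_f\|=|D(u+f)|$. Since $\mathcal H^n(\gamma)=0$, the lattice inequality for $BV$ functions gives
\begin{equation}\label{eqn:lattice}
\|T_{f\vee f'}\|+\|T_{f\wedge f'}\|\le\|T_f\|+\|T_{f'}\|
\end{equation}
as measures. By Theorem \ref{thm:facts}(e), there is $\eps_0$ such that $m(f)>m(b)$ whenever $0<\|f-b\|_{L^1}\le\eps_0$. If $f=b$ outside a ball of radius $r_0$ and $m(f)<m(b)$, the Poincar\'e inequality gives $\|f-b\|_{L^1}\le Cr_0m(b)$. This is impossible for small $r_0$. So under the first hypothesis of (a) we have $m(f\wedge b)\ge m(b)$, and \eqref{eqn:lattice} gives the conclusion. The second case is symmetric.

For (b), exchange $\Sigma_0$ and $\Sigma_1$ if necessary so that $\bar h=\max h\ge1$. Let $b_-=0\vee(h-\bar h+1)$. Let $b_+=1\wedge h$ if $h\ge0$, and $b_+=1$ otherwise. Minimize $m$ over compactly supported $f$ with $b_-\le f\le b_+$. A minimizer exists, because the nearest point projection onto a large ball $B$ sends $T_f$ to $T_{f1_B}$ and does not increase mass. By (a), a competitor which agrees with $f$ outside a ball of radius $r_0$ can be truncated to satisfy the constraints without gaining mass. So $T_f$ is locally mass-minimizing. Now $f$ is a nonzero indicator function, so $f\ne0,h$. Finally, $|T_f|=|\Sigma_i|$ would force $T_f=[\Sigma_i]$, because every component of $\Sigma_i$ has nonempty boundary.

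For (c), suppose that $\Sigma_0$ and $\Sigma_1$ meet at $x\notin\gamma$. Near $x$ we have $[\Sigma_i]=\del[1_{E_i}]$ and $h=1_{E_1}-1_{E_0}+c$. As $h$ takes only the values $0$ and $1$, one $E_i$ contains the other. By the strong maximum principle $\Sigma_0=\Sigma_1$ near $x$, and it follows that they share a component. Hence they meet only along $\gamma$. By the Hopf lemma their conormals differ at every point of $\gamma$. So $\Sigma_0\cup\Sigma_1$ is locally a Lipschitz graph, across which $h$ jumps.
\end{proof}

The next lemma contains all the min-max theory that we need.

\begin{lemma}\label{lem:minmax}
Suppose that $h=1_\Omega$. Then there is an integral varifold $V$ supported in $\overline\Omega$ such that:
\begin{enumerate}
\item the mass of $V$ exceeds the areas of both $\Sigma_0$ and $\Sigma_1$;
\item $V$ is stationary in $\R^{n+1}\setminus\gamma$, $\|V\|(\gamma)=0$, and $\dim(\sing V\setminus\gamma)\le n-7$;
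\item each $p\in\gamma$ is the center of a ball $B$ such that $V$ is the limit of an admissible sequence in $B\setminus\{p\}$ with boundary $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cX$ be the set of integer-valued $BV$ functions with $0\le f\le h$. For $f\in\cX$ the current $T_f$ has multiplicity one and is supported in $\overline\Omega$. The sublevel sets of $m$ in $\cX$ are compact in $L^1$. \emph{Truncation} will mean the map $f\mapsto(f\vee0)\wedge h$, which does not increase $L^1$ distances.

A \emph{$\delta$-chain} is a finite sequence in $\cX$ whose consecutive terms are within $\delta$ in $L^1$. Let $W_\delta$ be the infimum of $\max m$ over the $\delta$-chains from $0$ to $h$, and let $W=\sup_{\delta>0}W_\delta$. The functions $h1_{\{x_1<t\}}$ show that $W<\infty$. For small $\eps$, every fine chain meets the set $\{f\in\cX:\eps\le\|f\|_{L^1}\le2\eps\}$. The minimum of $m$ on this set is attained, so it exceeds $m(0)$. The same holds near $h$, and therefore
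\[
W>\max\{m(0),m(h)\}.
\]

\medskip
\emph{Step 1: there are radii $s_1,s_2,\ldots$ with the following property. For each $j$, each sufficiently small $\eta>0$ and each $\delta>0$, there is a $\delta$-chain from $0$ to $h$ on which $m\le W+\eta/10$, and whose terms with $m(f)>W-\eta$ satisfy}
\begin{equation}\label{eqn:noconc}
\|T_f\|(B_{s_l}(x))\le 42/l\quad\text{for all $x$ and all $l\le j$.}
\end{equation}

Let $\cV$ be the compact metrizable space of varifolds supported in $\overline\Omega$ with mass at most $W+1$. Let $\cV_l$ be the closed subset of those whose weight has an atom of mass at least $1/l$. Each $V\in\cV_l$ admits a smooth compactly supported field $X$, vanishing on $\gamma$, with $\delta V(X)<-1$. To see this, let $x$ be the atom, and let $\chi$ be a cutoff function equal to $1$ near $0$. If $x\notin\gamma$, take a large multiple of $-\chi((y-x)/\eps)(y-x)$ with $\eps$ small. If $x\in\gamma$, replace the last factor by $y-\pi(y)$, where $\pi$ is the nearest point projection onto $\gamma$. At $x$ this factor has divergence at least $1$ on every $n$-plane. In both cases the derivative of the field is bounded independently of $\eps$, so only the atom contributes as $\eps\to0$.

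A partition of unity gives a continuous map $X_l$ from $\cV$ to a finite-dimensional space of fields vanishing on $\gamma$, such that $\delta V(X_l(V))\le0$ on $\cV$ and $\delta V(X_l(V))\le-1$ on a neighborhood $\cN_l$ of $\cV_l$. We may assume $X_l(|\Sigma_i|)=0$. By compactness we can choose $s_l$ so that $\|V\|(B_{2s_l}(x))\le1/l$ for all $x$ and all $V\notin\cN_l$. This applies in particular to $V=|\Sigma_i|$.

Let $\Phi_V=\mathrm{id}+2\eta\sum_{l\le j}X_l(V)$. The mass of $(\Phi_V)_\sharp V$ exceeds that of $V$ by at most $C\eta^2$, and by at most $C\eta^2-2\eta$ if $V\in\bigcup_{l\le j}\cN_l$. Take a $(\delta/8)$-chain from $0$ to $h$ with $m\le W+\eta^2$. For consecutive terms $f,f'$ and $t\in[0,1]$, put
\[
V_t=(1-t)|T_f|+t|T_{f'}|.
\]
Push $T_f$ and $T_{f'}$ forward by $\Phi_{V_t}$. By the homotopy formula this changes $f$ and $f'$ by at most $C\eta$ in $L^1$. So, by Lemma \ref{lem:order}(a), truncating the results does not increase their mass. We obtain $f_t,f_t'\in\cX$, continuous in $t$ and within $\delta/4$ of each other. For small $\eta$,
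\[
(1-t)m(f_t)+t\,m(f_t')\le W+\eta/100,
\]
and the left side is at most $W-\eta$ if $V_t\in\bigcup_{l\le j}\cN_l$.

For each $t$ we select one of $f_t,f_t'$. If one has $m\le W-\eta$, select it. Otherwise $V_t\notin\bigcup_{l\le j}\cN_l$. In that case select $f_t$ if $t<1/20$, select $f'_t$ if $t>19/20$, and select the one with smaller mass for the remaining $t$. The last inequality shows that the selected function has $m\le W+\eta/10$. It comes from a current with coefficient at least $1/20$ in $V_t$, which therefore has mass at most $20/l$ in each ball of radius $2s_l$. After the pushforward, the mass in a ball of radius $s_l$ is at most $40/l$. By \eqref{eqn:lattice}, truncation adds at most $2/l$. Sampling $t$ finely and concatenating gives the required chain.

\medskip
Say that $f\in\cX$ is \emph{$\eps$-minimizing} in an open set $U$ if, for some $\delta>0$, there is no $\delta$-chain $f=f_0,\dots,f_k$ with
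\begin{equation}\label{eqn:descent}
\spt(f_i-f)\subset U,\qquad m(f_i)\le m(f)+\delta,\qquad m(f_k)<m(f)-\eps.
\end{equation}
We call a chain satisfying \eqref{eqn:descent} a \emph{descent} in $U$.

\medskip
\emph{Step 2: for each $j$ there is $f\in\cX$ which satisfies \eqref{eqn:noconc} and $|m(f)-W|\le1/j$, and which, for all $x$ and all $r\ge1/j$, is $(1/j)$-minimizing in at least one of the sets}
\begin{equation}\label{eqn:pair}
B_r(x),\qquad\R^{n+1}\setminus\overline{B_{5r}(x)}.
\end{equation}

Suppose not. Fix a small $\eta\le1/(10j)$, let $(2j+1)\delta\le\eta/100$, and take the chain from Step 1. Call a term \emph{high} if $m>W-\eta$. The endpoints are not high. Each high term $f$ has a pair \eqref{eqn:pair} such that $f$ has a descent in each member $U$ of the pair. Denote the end of this descent by $f^U$. Write $f\sim f'$ if $f$ and $f'$ are joined by a $\delta$-chain with $m\le W-\eta/4$. We will show that $0\sim h$. Since $\delta$ is arbitrarily small, this contradicts the definition of $W$.

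We use the following gluing. Suppose that $\|f-f'\|_{L^1}\le\delta$, and that $U,U'$ are at distance at least $1/j$. By slicing there is $t\in(0,1/j)$ such that, with $P$ the $t$-neighborhood of $U$, the functions $G=f1_P+f'(1-1_P)$ and $G'=f'1_P+f(1-1_P)$ satisfy
\[
m(G)+m(G')\le m(f)+m(f')+2j\delta.
\]
Both are within $\delta$ of $f$ and of $f'$. A descent of $f$ in $U$ can be applied to any element of $\cX$ which equals $f$ in $U$, and produces the same changes of mass.

(i) If $f$ is high with pair $U,U'$, then $f^U\sim f^{U'}$. Start from $f^U$, perform the descent in $U'$, and then undo the one in $U$. Along the way $m\le m(f)-10\eta+\delta$.

(ii) Suppose that $f$ is high with pair $U,U'$, and that $f'\in\cX$ is within $\delta$ of $f$ and has $m(f')\le W-\eta$. Then $f'\sim f^U$. Indeed, one of $G,G'$ has $m\le W-0.4\eta$. If it is $G$, step from $f'$ to $G$, descend in $U$, and step to $f^U$. If it is $G'$, do the same with $U'$ and use (i).

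(iii) Let $f,f'$ be consecutive high terms. We can choose a member $U$ of the pair of $f$, and a member $U'$ of the pair of $f'$, at distance at least $1/j$. Indeed, if $r\le r'$ and $B_r(x)$ is at distance less than $r$ from $B_{r'}(x')$, then $B_r(x)\subset B_{4r'}(x')$. Form $G$ and $G'$. If $m(G')\le W-\eta$, then $f^U\sim G'\sim f'^{U'}$ by (ii). Otherwise $m(G)\le W+2\eta$. Then step from $f^U$ to $G+f^U-f$, descend in $U'$, undo the descent in $U$, and step to $f'^{U'}$. Along the way $m\le W-8\eta+\delta$.

Together these give $0\sim h$.

\medskip
\emph{Step 3: proof of (a) and (b).} From now on $f_j$ denotes the function given by Step 2. After passing to a subsequence, one of two things happens. Either there is a fixed $r>0$ such that each $f_j$ is $(1/j)$-minimizing in every ball of radius $r$, or $f_j$ fails to be so in a ball $B_{r_j}(x_j)$ with $1/j\le r_j\to0$ and $x_j$ convergent. In the second case $f_j$ is $(1/j)$-minimizing outside $\overline{B_{5r_j}(x_j)}$. In both cases each $p\in\R^{n+1}$ has a radius $\rho(p)\in(0,r_0)$ with the following property: for each annulus $U=B_t(p)\setminus\overline{B_s(p)}$ with $0<s<t\le\rho(p)$, the function $f_j$ is $(1/j)$-minimizing in $U$ for large $j$. We may assume that $|T_{f_j}|\to V$. Then $V$ has mass $W$, and $\|V\|$ has no atoms by \eqref{eqn:noconc}.

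For such an annulus $U$, Lemma \ref{lem:order}(a) shows that there is no descent even if its terms are allowed to leave $\cX$. By the isoperimetric inequality, a sequence of currents which is fine in the flat norm comes from a sequence of functions which is fine in $L^1$. If the currents change only in $U$, then each step changes the function by an integer constant on the inner ball, and for a fine sequence this constant is zero. Hence $V$ is almost minimizing in $U$ when $U\cap\gamma=\emptyset$.

Next, $\delta V(X)=0$ for every $X\in C_c^\infty(U,\R^{n+1})$ which vanishes on $\gamma$. Otherwise the flow of $X$ or $-X$ would decrease the mass of $T_{f_j}$ monotonically, by an amount independent of large $j$. For $p\in\gamma$ take $X=\psi(y)\chi((y-\pi(y))/\eps)(y-\pi(y))$ with $0\le\psi\in C_c^\infty(U)$, and let $\eps\to0$. This gives $\|V\|(\gamma\cap U)=0$, and so $\|V\|(\gamma)=0$. For $p\notin\gamma$, the absence of atoms lets us cut off radial fields near $p$. So the monotonicity formula holds about $p$, and $\|V\|(B_r(p))\le Cr^n$. Since $n\ge2$, it follows that $V$ is stationary across $p$. Theorem \ref{thm:facts}(f) now gives (b).

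\medskip
\emph{Step 4: proof of (c).} Fix $p\in\gamma$ and a small $\rho\le\rho(p)$. Since $\Omega$ is Lipschitz, we may assume that $\overline\Omega\cap B_\rho(p)$ misses $(\gamma\cap B_\rho(p))+K$ for some open cone $K$. For $s<\rho/4$ let
\[
U=B_\rho(p)\setminus\overline{B_s(p)},\qquad U'=B_{\rho/2}(p)\setminus\overline{B_{2s}(p)}.
\]
For large $j$, choose $\delta_j$ for which $f_j$ has no descent in $U$. Consider the ends of all $\delta_j$-chains from $f_j$ whose terms equal $f_j$ outside $\overline{U'}$ and have $m\le m(f_j)+\delta_j$. They form a compact set. Let $f_j^*$ minimize $m$ on it.

By truncation, $f_j^*$ minimizes $m$ among all functions within $\delta_j$ of it which equal it outside $\overline{U'}$. Therefore $T_{f_j^*}$ is locally mass-minimizing in $U'$, by the Poincar\'e inequality, and is stable in $U'\setminus\gamma$. It has multiplicity one, so $q=0$ in Theorem \ref{thm:facts}(d). Thus a subsequence of the supports is admissible in $U'$, with limit $V^*=\lim|T_{f_j^*}|$.

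We claim that $V^*=V$ in $U'$. Concatenation of chains shows that $f_j^*$ is still $(1/j)$-minimizing in $U$. As in Step 3, $V^*$ is stationary and integral in $U\setminus\gamma$, with singular set of dimension at most $n-7$. Moreover $V^*=V$ outside $\overline{U'}$. Consider the components of the two supports in $U\setminus\gamma$. By Theorem \ref{thm:facts}(b) and analytic continuation, those which are not contained in $\overline{U'}$ are the same for $V$ and $V^*$, with the same multiplicities. For either varifold, the remaining components form a varifold which is stationary in $\R^{n+1}\setminus\gamma$ and supported in $B_\rho(p)$. If $a$ is its mass, Theorem \ref{thm:facts}(c) at the radii $\rho$ and $2\rho$ gives $a\le2^{-n}e^{C\rho}a$. So $a=0$ when $\rho$ is small, and the claim follows. Letting $s\to0$ and taking a diagonal sequence proves (c).
\end{proof}

\section{Proof of Main Theorems}

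Call an admissible sequence \emph{regular} at $p\in\gamma$ if there is $r>0$ such that, for all large $k$, $\Sigma_k\cap B_r(p)$ is smooth and satisfies $|A|\le1/r$. Both main theorems will be deduced from the following curvature estimate and its proof.

\begin{theorem}\label{thm:curv}
An admissible sequence is regular at every point of its boundary.
\end{theorem}

We argue by induction on the density. Lemma \ref{lem:cone} treats cones, Lemma \ref{lem:jacobi} treats the case in which $g$ is a Jacobi field, and Lemma \ref{lem:bern} contains the inductive step. We begin with three remarks.

First, suppose that the sequence is regular at $p$. In a smaller ball, $\Sigma_k$ consists of a bounded number of disjoint graphs. One of them has boundary $\gamma_k$, and the others have no boundary and miss $\gamma_k$. By Schauder estimates, a subsequence converges smoothly, sheet by sheet and up to the boundary. The limit sheets without boundary which pass through $p$ coincide, by the maximum principle. They are tangent to $\gamma$ at $p$, since their approximations miss $\gamma_k$. So
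\begin{equation}\label{eqn:split}
V=|S|+q|S'|\quad\text{near }p,
\end{equation}
with $S,S',q$ as in Theorem \ref{thm:main1}(b).

Second, let $L$ be an $(n-1)$-dimensional subspace, and let $d(x)$ be the distance from $x$ to $L$. On a minimal hypersurface with local unit normal $\nu$, let $w$ be the orthogonal projection of $\nu$ onto $L$, and let $g=|w|$. Since $\Delta w=-|A|^2w$, we have on $\{g>0\}$
\begin{equation}\label{eqn:g}
\Delta g+|A|^2g=\frac{\Xi}{g},\qquad \Xi:=|\nabla w|^2-|\nabla g|^2=g^2|\nabla(w/g)|^2.
\end{equation}
Take an orthonormal basis of $L$ whose first vector is parallel to $w$. Its tangential projections are orthogonal, and have length at least $\sqrt{1-g^2}$. In a frame adapted to them, $|\nabla w|^2\ge(1-g^2)\sum_{i<n}\sum_{j}A_{ij}^2$. Since $A$ is symmetric and trace-free, this gives
\begin{equation}\label{eqn:A}
|A|^2\le2(n+1)|\nabla w|^2\quad\text{where }g\le1/2.
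\end{equation}

Third, suppose that $V$ is stable in $\R^{n+1}\setminus L$ and that $g=0$ on its regular part. Then $A=0$ by \eqref{eqn:A}. By Theorem \ref{thm:facts}(b), $\spt V\setminus L$ is a locally finite disjoint union of hyperplanes parallel to $L$ and half-hyperplanes bounded by $L$. In particular it has no singular points.

\vspace{3mm}

A finite sum of half-hyperplanes bounded by $L$ will be called a \emph{book}. The next lemma plays the role of the rotating half-hyperplanes in \cite{EW}. We know nothing yet about regularity along $L$, so we use the maximum principle for the angle in integral form, as in \cite{HS}.

\begin{lemma}\label{lem:cone}
Let $\mathbf C$ be an integral varifold cone in $\R^{n+1}$, stable in $\R^{n+1}\setminus L$, with $\|\mathbf C\|(L)=0$. If $\spt\mathbf C$ misses $L+K$ for a nonempty open cone $K$, then $\mathbf C$ is a book.
\end{lemma}

\begin{proof}
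We can choose polar coordinates $(d,\theta)$ on $L^\perp$ so that $\spt\mathbf C$ lies in a wedge $\{0\le\theta\le\alpha\}$ with $\alpha<2\pi$. Then $\theta$ is smooth and bounded near $\spt\mathbf C\setminus L$. The rotation field $J=d^2D\theta$ has zero divergence on every plane, and $|J|=d$. Let $\psi=\psi(|x|)\geq0$ be smooth with compact support. Let $\chi=\chi(d)$ vanish for $d\le\eps$ and equal $1$ for $d\ge2\eps$, with $0\le\chi'\le2/\eps$. As $x$ is tangent to $\mathbf C$ and orthogonal to $J$, we have $\nabla\psi\cdot J=0$. Stationarity with respect to $\theta\psi\chi J$ gives
\[
\int\psi\chi\, d^2|\nabla\theta|^2\,d\|\mathbf C\|=-\int\theta\psi\,\nabla\chi\cdot J\,d\|\mathbf C\|\le C\|\mathbf C\|(\spt\psi\cap\{d\le2\eps\}).
\]
The right side tends to $0$ with $\eps$. So $\theta$ is constant on each component of $\reg\mathbf C\setminus L$. The lemma follows from Theorem \ref{thm:facts}(b) and the constancy theorem.
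\end{proof}

In particular, the limit of an admissible sequence has density in $\{\frac12,1,\frac32,\dots\}$ at each boundary point. The lower bound comes from upper semicontinuity of density.

By an \emph{entire limit} we mean the limit $M$ of an admissible sequence in $\R^{n+1}$, with boundary a subspace $L$, whose density at infinity $\Theta(M,\infty)$ is finite. By monotonicity, $\Theta(M,\infty)$ bounds the density ratio of every ball centered on $L$. The tangent cones of $M$ at infinity are books. We call $M$ \emph{regular} if the sequence is regular at every point of $L$.

\begin{lemma}\label{lem:jacobi}
Let $M$ be a regular entire limit. If $Q(g,\zeta)=0$ for all $\zeta\in C_c^\infty(\reg M\setminus L)$, then $g=0$.
\end{lemma}

\begin{proof}
Let $\bn:L\to L^\perp$ be the inward conormal of the sheets $S$ in \eqref{eqn:split}. Then
\begin{equation}\label{eqn:force}
\delta M(X)=-\int_LX\cdot\bn\,d\mathcal H^{n-1}.
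\end{equation}
With $\theta$ as in the previous proof, $\vartheta=\theta(\bn)$ is a smooth function from $L$ to $[0,\alpha]$, where $\alpha<2\pi$.

Take one of the sheets $S$, with $S\setminus L$ connected. There $g$ is a nonnegative Jacobi field, so either $g=0$ or $g>0$. In the second case $w/g$ is constant by \eqref{eqn:g}. So for each $e\in L$, the Jacobi field $\nu\cdot e$ is either identically zero or nowhere zero on $S\setminus L$. It vanishes on $L$, where
\[
\del_{\bn}(\nu\cdot e)=D_e\nu\cdot\bn=-\nu\cdot D_e\bn=\pm\del_e\vartheta.
\]
By the Hopf lemma, the zero set of $\del_e\vartheta$ is open. It is also closed, so it is empty or all of $L$.

Suppose that $D\vartheta(0)\ne0$. Then $\vartheta$ is a strictly increasing function of $t=y\cdot D\vartheta(0)$ alone. Since $\alpha<2\pi$, the limits $\bn_\pm$ of $\bn$ as $t\to\pm\infty$ are different vectors. By \eqref{eqn:force}, a tangent cone of $M$ at infinity has first variation
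\[
-\int_{L\cap\{t>0\}}X\cdot\bn_+\,d\mathcal H^{n-1}-\int_{L\cap\{t<0\}}X\cdot\bn_-\,d\mathcal H^{n-1}.
\]
This is impossible, because a book is invariant under translation along $L$.

Hence $\vartheta$ is constant, and the Hopf lemma gives $w=0$ on each $S$. The sheets $S$ therefore lie in one half-hyperplane $H$. By Theorem \ref{thm:facts}(b) and analytic continuation, $H\setminus L$ is a component of $\spt M\setminus L$ and consists of regular points. Over compact subsets of $H\setminus L$, the nearby part of $\Sigma_k$ is a union of ordered graphs. Since $L$ is connected, the local sheets attached to $\gamma_k$ all continue into the same graph. So, for each $R$, one component of $\Sigma_k\cap B_R$ contains $\gamma_k\cap B_R$ and converges to $H\cap B_R$ with multiplicity one. The other components have no boundary, and are stable in all of $B_R$.

Thus $M'=M-|H|$ is stable in all of $\R^{n+1}$. If $M'\neq0$, take a tangent cone of $M'$ at infinity. It is a book whose singular set has dimension at most $n-7$, so it is a multiple of a hyperplane $P\supset L$. By Theorem \ref{thm:facts}(a) the blow-downs converge smoothly near the origin. Hence every tangent plane of $M'$ is parallel to $P$, and $g=0$.
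\end{proof}

For an integer $N\ge0$, let $(\mathrm P_N)$ be the statement that every admissible sequence is regular at each boundary point where its limit has density at most $N/2$. The statement $(\mathrm P_0)$ is vacuous.

\begin{lemma}\label{lem:bern}
Assume $(\mathrm P_{N-1})$. If $M$ is a regular entire limit with $\Theta(M,\infty)\le N/2$, then $g=0$ on $M$.
\end{lemma}

\begin{proof}
Integrals are taken with respect to $\|M\|$, and constants $C$ may depend on $M$. Put $g_0=1/(8(n+1))$. By \eqref{eqn:split}, $g(x)\to0$ as $x$ tends to any point of $L$.

\medskip
\emph{Step 1: there is $\Lambda\geq1$ with the following property. For each $x\in\reg M\setminus L$ with $g(x)\ge g_0$ there is $\zeta\in C_c^\infty(\reg M\setminus L)$ such that, with $r=d(x)$,}
\begin{equation}\label{eqn:zeta}
\begin{gathered}
\spt\zeta\subset B_{\Lambda r}(x)\cap\{d>r/\Lambda\},\qquad Q(g,\zeta)\ge r^{n-2},\\
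|\zeta|+r|\nabla\zeta|+r^2|\Delta\zeta|+r|A|\le\Lambda\quad\text{on }\spt\zeta.
\end{gathered}
\end{equation}

Suppose that this fails at $x_j$ with $\Lambda=j$. Translate $M$ along $L$ and dilate, to obtain $M_j$ for which $x_j$ is a unit vector in $L^\perp$. After passing to a subsequence, $M_j\to M_\infty$ and $x_j\to x_\infty\in\spt M_\infty$. By a diagonal argument $M_\infty$ is an entire limit, and $\Theta(M_\infty,\infty)\le N/2$.

The function $g$ does not vanish identically on $M_\infty$. If it did, $x_\infty$ would be a regular point by the third remark above, and smooth convergence would give $g(x_\infty)\ge g_0$. So $M_\infty$ is not a book, and by Lemma \ref{lem:cone} it is not a cone about any point of $L$. By monotonicity its density at each point of $L$ is less than $N/2$, and hence at most $(N-1)/2$. By $(\mathrm P_{N-1})$, $M_\infty$ is regular.

Lemma \ref{lem:jacobi} now gives $\zeta\in C_c^\infty(\reg M_\infty\setminus L)$ with $Q(g,\zeta)=2$. Extend $\zeta$ to a smooth function on $\R^{n+1}$ with compact support disjoint from $L\cup\sing M_\infty$. On this support $M_j$ converges smoothly. Since $Q(g,\zeta)=-\int g(\Delta\zeta+|A|^2\zeta)$, the restriction of $\zeta$ to $M_j$ satisfies \eqref{eqn:zeta} for large $j$, with a fixed $\Lambda$. This is a contradiction.

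\medskip
\emph{Step 2: a Caccioppoli inequality.} Choose a maximal family of points $x_i\in\{g\ge g_0\}$ such that, with $d_i=d(x_i)$, the balls $B_{d_i/20}(x_i)$ are disjoint. Then the balls $B^i=B_{d_i/4}(x_i)$ cover $\{g\ge g_0\}$. If $B^i$ meets $B_t$, then $|x_i|\le4t/3$. Since $g\to0$ at $L$, this happens for only finitely many $i$. Let $\zeta_i$ be given by Step 1 at $x_i$. If $y\in\spt\zeta_i$, then $d_i$ is comparable to $d(y)$ and $|x_i-y|\le Cd(y)$. So the supports of the $\zeta_i$ have bounded overlap. Define
\[
Y(\kappa,t)=\|M\|(\{g>\kappa\}\cap B_t)+\sum_{i:\,B^i\cap B_t\ne\emptyset}d_i^n.
\]

Fix $0<\kappa<g_0$ and $0<s<t$, and write $Y=Y(\kappa,t)$ and $\ell=1/(t-s)$. Let
\[
\phi=\min\{1,\ell(t-|x|)^+\},\qquad v=(g-\kappa)^+.
\]
The function $v\phi$ has compact support in $\R^{n+1}\setminus L$. Put $a_i=\sup_{B^i}\phi$, and
\[
Z=\sum_ia_i^2d_i^{n-2},\qquad F=\int v^2|\nabla\phi|^2,\qquad E=\int_{\{g>\kappa\}}\Big(|\nabla v|^2+\frac vg\,\Xi\Big)\phi^2.
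\]
Then $F\le\ell^2Y$. We claim that there is $\kappa_0\in(0,g_0)$, independent of $s$ and $t$, such that
\begin{equation}\label{eqn:cacc}
E+Z\le C\ell^2Y\quad\text{whenever }\kappa\le\kappa_0.
\end{equation}

Stability in $B_{d_i/2}(x_i)$ gives $\int_{B^i}|A|^2\le Cd_i^{n-2}$. On $\{\kappa<g<g_0\}$, inequality \eqref{eqn:A} and the choice of $g_0$ give
\[
|A|^2v\le2(n+1)g_0\,\frac vg\,(|\nabla g|^2+\Xi)\le\frac14\Big(|\nabla v|^2+\frac vg\,\Xi\Big).
\]
Hence $\int|A|^2v\phi^2\le E/4+CZ$. Multiplying \eqref{eqn:g} by $v\phi^2$ and integrating gives
\begin{equation}\label{eqn:ibp}
E=\int|A|^2gv\phi^2-2\int v\phi\,\nabla v\cdot\nabla\phi\le\frac E4+CZ+\frac E2+2F.
\end{equation}
So $E$ and $\int|A|^2v\phi^2$ are both at most $C(Z+F)$. Since $g-v=\kappa$ where $v>0$, the equality in \eqref{eqn:ibp} also yields
\begin{equation}\label{eqn:Qup}
Q(v\phi,v\phi)\le F+\kappa\int|A|^2v\phi^2\le CF+C\kappa Z.
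\end{equation}

We now bound $Q(v\phi,v\phi)$ from below. On $\spt\zeta_i$ we have $|v\phi-a_ig|\le\kappa a_i+C\ell d_i$. So by \eqref{eqn:zeta},
\[
Q(v\phi,\zeta_i)=-\int v\phi\,(\Delta\zeta_i+|A|^2\zeta_i)\ge(1-C\kappa)a_id_i^{n-2}-C\ell d_i^{n-1}.
\]
Let $\zeta=\sum_ia_i\zeta_i$. By bounded overlap, $Q(\zeta,\zeta)\le CZ$. Since $Q$ is nonnegative, it satisfies the Cauchy--Schwarz inequality. Therefore
\[
(1-C\kappa)Z-C\ell Z^{1/2}Y^{1/2}\le Q(v\phi,\zeta)\le CZ^{1/2}Q(v\phi,v\phi)^{1/2}.
\]
For small $\kappa$, this and \eqref{eqn:Qup} give $Z\le C\ell^2Y+C\kappa Z$. We absorb the last term and obtain \eqref{eqn:cacc}.

\medskip
\emph{Step 3: iteration.} Let $\kappa<\kappa'\le\kappa_0$. The Michael--Simon inequality for $(v\phi)^2$, together with H\"older's inequality, gives
\[
(\kappa'-\kappa)^2\|M\|(\{g>\kappa'\}\cap B_s)\le\int(v\phi)^2\le CY^{2/n}\int|\nabla(v\phi)|^2\le C\ell^2Y^{1+2/n}.
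\]
If $B^i$ meets $B_s$, then $a_i=1$ and $d_i^2\le Y^{2/n}$. So the sum of $d_i^n$ over these $i$ is at most $Y^{2/n}Z$. Altogether,
\[
Y(\kappa',s)\le\frac{C\,Y(\kappa,t)^{1+2/n}}{(\kappa'-\kappa)^2(t-s)^2}.
\]
Fix $\kappa\le\kappa_0$, and let $y_j=R^{-n}Y\big((1-2^{-j-1})\kappa,\,(1+2^{-j})R\big)$. Then
\[
y_{j+1}\le C\kappa^{-2}16^jy_j^{1+2/n}.
\]
So $y_j\to0$ if $y_0$ is below a threshold which does not depend on $R$.

Every sequence of blow-downs of $M$ has a subsequence converging to a book, smoothly away from $L$. So for each $\sigma\in(0,1)$ we have $\{g>\kappa/2\}\cap B_{3R}\subset\{d<\sigma R\}$ when $R$ is large. The disjoint balls $B_{d_i/20}(x_i)$ have mass at least $c(n)d_i^n$. It follows that
\[
y_0\le CR^{-n}\|M\|(B_{3R}\cap\{d<2\sigma R\})\le C\sigma.
\]
Hence $g\le\kappa$ in $B_R$ for all large $R$. Since $\kappa$ is arbitrarily small, $g=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:curv} and \ref{thm:main2}]
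Assume $(\mathrm P_{N-1})$. Let $\Sigma_k$ be admissible with limit $V$, and suppose that $\Theta(V,p)\le N/2$. For $y\in\gamma_k$ near $p$, let $\rho_k(y)$ be the supremum of those $r$, less than a small fixed radius, for which $\Sigma_k\cap B_r(y)$ is smooth with $|A|\le1/r$. This function is positive and $1$-Lipschitz.

If the sequence is not regular at $p$, then along a subsequence there are $p_k\to p$ with $s_k:=\rho_k(p_k)^{1/2}\to0$. Let $y_k$ maximize $(s_k-|y-p_k|)/\rho_k(y)$ on $\gamma_k\cap\overline{B_{s_k}(p_k)}$. Call the maximum $2R_k$, and put $\lambda_k=\rho_k(y_k)$. Then $R_k\to\infty$, $\lambda_k\to0$, and $\rho_k\ge\lambda_k/2$ on $\gamma_k\cap B_{R_k\lambda_k}(y_k)$.

So a subsequence of $(\Sigma_k-y_k)/\lambda_k$ converges to a regular entire limit $M$, and monotonicity gives $\Theta(M,\infty)\le N/2$. By Lemma \ref{lem:bern} and the third remark, $M$ is flat and has no singular points off $L$. The convergence is therefore smooth, sheet by sheet, on all compact sets. Thus the curvature of the rescaled hypersurfaces tends to zero in $B_2$, contrary to the definition of $\lambda_k$. This proves $(\mathrm P_N)$ for all $N$, which is Theorem \ref{thm:curv}.

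If $\Sigma$ is as in Theorem \ref{thm:main2}, the constant sequence exhibits $|\Sigma|$ as a regular entire limit. Lemma \ref{lem:bern} gives $g=0$. Since $\Sigma$ is connected and has boundary $L$, it is a half-hyperplane.
\end{proof}

Lemma \ref{lem:minmax} provides admissible sequences only in punctured balls, so we must still remove an isolated point.

\begin{lemma}\label{lem:puncture}
Let $\gamma$ be smooth in a ball $B$ centered at $p\in\gamma$. Let $V$ be a varifold of finite mass in $B$ with $\|V\|(\{p\})=0$, which is the limit of an admissible sequence $\Sigma_k$ in $B\setminus\{p\}$ with boundary $\gamma$. Then \eqref{eqn:split} holds at $p$.
\end{lemma}

\begin{proof}
Take $p=0$, and let $L=T_0\gamma$. Let $\lambda_i\to0$ be such that the dilations of $V$ by $\lambda_i^{-1}$ converge to a tangent cone $\mathbf C$. By Lemma \ref{lem:cone}, $\mathbf C$ is a book. If $k_i\to\infty$ fast enough, then $\Sigma_i'=\lambda_i^{-1}\Sigma_{k_i}$ is admissible in $\R^{n+1}\setminus\{0\}$ with limit $\mathbf C$. By Theorems \ref{thm:curv} and \ref{thm:facts}(a), the convergence is smooth, sheet by sheet, away from $0$. Applying \eqref{eqn:split} at a point of $L\setminus\{0\}$ gives $\mathbf C=|H|+q|P|$, for a half-hyperplane $H$ and a hyperplane $P\supset L$. The integer $q$ is determined by $\Theta(V,0)$.

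We claim that, in a fixed annulus about $0$ and for large $i$, the hypersurface $\Sigma_i'$ consists of $q+1$ disjoint graphs. One is close to $H$ and carries the whole boundary, and the others are close to $P$ and have no boundary. If $q=0$ or $H\not\subset P$, there is only one sheet over $H\setminus L$, and it carries the whole boundary.

Suppose instead that $q>0$ and $H\subset P$, and pick $\xi\in K$. Then $\xi\notin P$, because $\spt\mathbf C$ misses $L+K$. Project onto $P$ along $\xi$. The image of the boundary cuts the annulus in $P$ into two contractible parts. Over the part close to $H$ we have $q+1$ ordered graphs. The ray in the direction $\xi$ from any boundary point misses $\Sigma_i'$. So every boundary point lies on the uppermost graph.

In all cases the remaining sheets form a finite covering of the annulus in $P$. This covering is trivial, since its sheets are ordered. The claim follows.

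The sequences $\lambda_i$ and $k_i$ were arbitrary. So this description holds for $\Sigma_k$ in $B_{4\lambda}\setminus B_\lambda$ whenever $\lambda$ is small and $k\ge k(\lambda)$, with gradients which tend to $0$ with $\lambda$. Let $k\to\infty$ along a diagonal subsequence. The graphs attached to the boundary converge to a minimal hypersurface $S$ in a punctured ball, with boundary $\gamma$ and density $1/2$ at $0$. By Theorem \ref{thm:facts}(c), $S$ is smooth at $0$.

The limits of the other graphs are pairwise equal or disjoint. They form finitely many minimal hypersurfaces without boundary in the punctured ball, each of density $1$ at $0$. Each is smooth at $0$ by Allard's theorem \cite{All72}, and is tangent to $L$ there. By the maximum principle there is at most one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
If neither $h$ nor $-h$ is an indicator function, let $V=|T|$ with $T$ from Lemma \ref{lem:order}(b). Then (a) and (b) hold by Theorem \ref{thm:facts}(d). Otherwise we may assume that $h=1_\Omega$, and we take $V$ from Lemma \ref{lem:minmax}. It has larger mass than $|\Sigma_0|$ and $|\Sigma_1|$, so it differs from both. Lemma \ref{lem:puncture} gives (b). The sheets $S$ and $S'$ do not cross away from $\gamma$, since $\dim(\sing V\setminus\gamma)\leq n-7$. So by the maximum principle, near $p$ either $S\subset S'$ or $S\cap S'\subset\gamma$. In particular $\sing V\setminus\gamma$ does not accumulate at $\gamma$, which gives (a).

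It remains to prove the last two assertions. Let $V_1$ be $\spt V$ taken with multiplicity one. Let $V_2$ be the set where $V$ has multiplicity at least two, also taken with multiplicity one. Both are stationary off $\gamma$, by Theorem \ref{thm:facts}(b). Recall that a compactly supported stationary varifold in $\R^{n+1}$ is zero.

Let $\gamma'$ be the set of $p\in\gamma$ at which $q>0$ and $S\subset S'$. By the dichotomy above, $\gamma'$ is open and closed in $\gamma$. If $\gamma'=\gamma$, then $V_1$ is stationary in $\R^{n+1}$, which is impossible. So $\gamma'=\emptyset$ if $\gamma$ is connected.

Suppose that $\gamma$ lies on the boundary of a strictly convex set. Then $\spt V$ lies in that set, by the convex hull property. The maximum principle shows that no sheet $S'$ passes through a point of $\gamma$. So $q=0$ everywhere, and again $\gamma'=\emptyset$.

When $\gamma'=\emptyset$, the varifold $V_2$ equals $0$ or $|S'|$ near each point of $\gamma$. It is then stationary in $\R^{n+1}$, and so $V_2=0$. Thus $V$ has multiplicity one.
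\end{proof}

\begin{thebibliography}{99}

\bibitem{All72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{All75} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. 101 (1975), 418--446.

\bibitem{Bel} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).

\bibitem{BLPS} C. Bellettini, M. M.-C. Li, D. Parise and L. Sarnataro, \emph{Regularity and compactness theory of stable free-boundary minimal hypersurfaces}, arXiv:2610.09596.

\bibitem{CDL} T. H. Colding and C. De Lellis, \emph{The min-max construction of minimal surfaces}, Surv. Differ. Geom. 8 (2003), 75--107.

\bibitem{DLR} C. De Lellis and J. Ramic, \emph{Min-max theory for minimal hypersurfaces with boundary}, Ann. Inst. Fourier 68 (2018), 1909--1986.

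\bibitem{EW} N. Edelen and Z. Wang, \emph{A Bernstein-type theorem for minimal graphs over convex domains}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 39 (2022), 749--760.

\bibitem{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. 110 (1979), 439--486.

\bibitem{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996), 443--467.

\bibitem{IM} D. Inauen and A. Marchese, \emph{Quantitative minimality of strictly stable extremal submanifolds in a flat neighbourhood}, J. Funct. Anal. 275 (2018), 1532--1550.

\bibitem{JS} J. Jost and M. Struwe, \emph{Morse--Conley theory for minimal surfaces of varying topological type}, Invent. Math. 102 (1990), 465--499.

\bibitem{LZ} M. M.-C. Li and X. Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces I: regularity theory}, J. Differential Geom. 118 (2021), 487--553.

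\bibitem{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{Mon} R. Montezuma, \emph{A mountain pass theorem for minimal hypersurfaces with fixed boundary}, Calc. Var. Partial Differential Equations 59 (2020); arXiv:1802.04757.

\bibitem{MT} M. Morse and C. Tompkins, \emph{The existence of minimal surfaces of general critical types}, Ann. of Math. 40 (1939), 443--472.

\bibitem{Pe} J. P\'erez, \emph{Stable embedded minimal surfaces bounded by a straight line}, Calc. Var. Partial Differential Equations 29 (2007), 267--279.

\bibitem{Pi} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

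\bibitem{Sh} M. Shiffman, \emph{The Plateau problem for non-relative minima}, Ann. of Math. 40 (1939), 834--854.

\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{SZ} P. Sternberg and K. Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. 141 (1998), 375--400.

\bibitem{WZ} G. Wang and X. Zhang, \emph{Regularity of stable capillary minimal hypersurfaces}, arXiv:2605.20964.

\bibitem{Wh} B. White, \emph{Half of Enneper's surface minimizes area}, in Geometric analysis and the calculus of variations, International Press, 1996, 361--367.

\end{thebibliography}

\end{document}
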